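\documentclass{amsart}
\usepackage{geometry}
\usepackage{amssymb, amsthm, amsmath, amsfonts}
\usepackage{hyperref}
\usepackage{parskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{emb}{Casson's Embedding Theorem}
\newtheorem*{whit}{Casson's Whitney Circle Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\inter}{\operatorname{int}}

\title{Universal $\mathbb{R}^4$'s via hollow handles in Stein surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We answer a question left open by Freedman and Taylor in 1986: their universal $\R^4$ is not the only smoothing of $\R^4$ in which every other smoothing embeds. In fact, there are continuum many. The first new example is obtained from an exotic $\R^4$ inside a Stein surface by a single cork twist. Its construction extends Bennett's method for placing large $\R^4$'s in Stein surfaces. The remaining examples are distinguished by divisibility properties of Seiberg--Witten invariants.
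\end{abstract}

\maketitle

\section{Introduction}

Among the uncountably many smoothings of $\R^4$, there is one that contains all of the others. Freedman and Taylor constructed in \cite{FT} an exotic $\R^4$, denoted $U$, that is unchanged by end-summing with any other $\R^4$. This absorption property determines $U$ up to diffeomorphism. It also implies that $U$ is \textit{universal}, by which we mean that every smooth manifold homeomorphic to $\R^4$ smoothly embeds in it. Freedman and Taylor left open whether this weaker property is already enough to determine $U$, and to our knowledge no second universal $\R^4$ has been found since. The goal of this paper is to show that there are as many universal $\R^4$'s as there could possibly be.

The difficulty is that the usual ways of distinguishing $\R^4$'s need an upper bound on their size. Gompf in \cite{G1}, Taubes in \cite{T1}, and Taylor in \cite{Tay} separate large $\R^4$'s by the compact manifolds that they contain. This cannot help here, because any two universal $\R^4$'s embed in each other. De Michelis and Freedman found uncountably many $\R^4$'s with the same compact submanifolds in \cite{DF}, and their method was extended to certain large $\R^4$'s in \cite{G2}, \cite{G5}, and \cite{B}. However, it requires compact subsets to embed in definite $4$-manifolds, which is never true of a universal $\R^4$. The $\R^4$'s distinguished by end Floer homology in \cite{EHL} are built from slice disk complements and are small.

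A different source of rigidity was introduced by Bennett in \cite{B}. She removes the topological core of a carefully chosen Casson handle from a closed $4$-manifold, and obtains a large $\R^4$ that embeds in a Stein surface. Such an $\R^4$ is not Stein, but it inherits the constraints of the ambient Stein surface and keeps them under end-sums. She also finds a compact submanifold of $U$ that embeds in no Stein surface. So a universal $\R^4$ never fits inside a Stein surface. We show that it can fail to do so only along a compact set.

\begin{theorem}\label{introV}
There is a universal $\R^4$ that is not diffeomorphic to $U$. It contains a copy of the Akbulut cork, and twisting this cork produces an $\R^4$ that smoothly embeds in a Stein surface.
\end{theorem}
\noindent The first sentence follows from the second, since Bennett's compact manifold appears in every neighborhood of infinity in $U$. This theorem is a combination of Theorem \ref{V} and Corollary \ref{notU}. The example is an end-sum of two $\R^4$'s, neither of which is universal. One embeds in a Stein surface, and the other is the interior of a flat ball in a compact smooth $4$-manifold.

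Once the end of a universal $\R^4$ is accessible to gauge theory, it can be varied.

\begin{theorem}\label{intromany}
There are continuum many diffeomorphism types of universal $\R^4$'s.
\end{theorem}
\noindent This is Theorem \ref{many}. In the language of \cite{G1}, it shows that the maximal compact equivalence class contains continuum many diffeomorphism types.

Our constructions start from a reinterpretation of Bennett's examples. Her $\R^4$'s are essentially Stein handlebodies in which every $2$-handle has been cancelled topologically, but not smoothly, by deleting a topological cocore. We call such handles \textit{hollow}. Adapting the link-slice argument of \cite{FT}, we show that every $\R^4$ embeds in an end-sum of $\R^4$'s that are each built by attaching hollow handles to $B^4$. Their framings are usually far from Stein. However, the framings can be repaired by running the handles many times over a $1$-handle, as in the work of Akbulut and Matveyev in \cite{AM2} and Akbulut and Yasui in \cite{AY}. The main observation is that one $1$-handle serves for infinitely many hollow handles at once. We cancel it topologically with a Casson handle. A single smooth disk spanning this Casson handle then undoes all of the repairs, and a compact modification is enough to supply that disk. For Theorem \ref{intromany}, we combine hollow handles with Gompf's infinite order cork from \cite{G6} and the surgeries on nullhomologous tori used in \cite{FPS}. For each prime $p$, this produces a compact subset of an $\R^4$ that forces Seiberg--Witten invariants to be divisible by $p$.

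\vspace{1em}
\textbf{Organization:} Section 2 introduces hollow handles and uses them to find smooth cores for Casson handles and to embed arbitrary $\R^4$'s. In Section 3, we place these handles in Stein surfaces and prove Theorem \ref{introV}. Section 4 constructs the uncountable family.

\vspace{1em}
\textbf{Conventions:} All manifolds are oriented. Embeddings are smooth unless they are called flat or topological, and they preserve orientation in codimension $0$. By ``an $\R^4$'' we mean a smooth manifold homeomorphic to $\R^4$. It is \textit{shaved} in $X$ if it is the interior of a flat topological ball in $X$ whose boundary is smooth near some point. By Theorem 8.1A of \cite{FQ}, every compact subset of an $\R^4$ lies in a shaved one, which can be chosen compatibly with a given end-sum ray. We use the following properties of the end-sum $\natural$, for which we refer to the appendix of \cite{G1} and Section 3 of \cite{B}. Finite and countable end-sums of $\R^4$'s do not depend on the rays or on the order and grouping of the summands. If $R_i$ is shaved in $N_i$ for each $i$, then $\natural_i R_i$ embeds in $\natural_i N_i$. Finitely many shaved $\R^4$'s with disjoint closures in a connected manifold can be joined along arcs to give an embedding of their end-sum. Stein domains are called compact Stein surfaces, and Chapter 11 of \cite{GS} contains the contact geometry that we need. For a knot $J$, we write $X_J$ for $B^4$ with a $0$-framed $2$-handle attached along $J$.

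\section{Hollow handles and the cores of Casson handles}

The goal of this section is to find a countable collection of explicit $\R^4$'s whose end-sum is universal.

We begin by recalling how a Casson handle sits inside a $2$-handle. Let $h=D^2\times D^2$, with core $D^2\times 0$ and attaching circle $a=\partial D^2\times 0$. A Casson handle $CH$ is the union of nested towers $T_1\subseteq T_2\subseteq\cdots$, with all boundary removed except the open attaching region. It has a standard embedding in $h$ (see \cite{C} or Section 2 of \cite{F}). Under this embedding, $T_n$ is the closed complement of a tubular neighborhood of a system $D_n$ of disjoint, boundary-parallel disks. The boundary $d_n$ of $D_n$ is an unlink in $\partial h$, obtained from the belt circle by $n$ rounds of ramified Whitehead doubling. Each component of the tubular neighborhood is a $2$-handle attached to $T_n$, and the part of $CH$ inside it is again a Casson handle with its standard embedding. Freedman proved in \cite{F} that $CH$ is homeomorphic to $D^2\times\R^2$ relative to its attaching region. We will use the following consequence.

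\begin{lemma}\label{homeo}
For every Casson handle and all sufficiently large $n$, there is a homeomorphism $\varphi$ of $h$ that restricts to the identity on $\partial h$ and sends $D_n$ into the complement of the core.
\end{lemma}

\begin{proof}
Let $\Delta\subseteq CH$ be the image of $D^2\times 0$ under Freedman's homeomorphism. Since $\Delta$ is compact, it misses the tubular neighborhood of $D_n$ for large $n$. Any loop in $h-\Delta$ can be moved off $D_n$ by general position, and then pushed into $CH-\Delta$. So $\pi_1(h-\Delta)$ is a quotient of $\pi_1(CH-\Delta)=\Z$, and it equals $\Z$ by Alexander duality. Two locally flat disks in $B^4$ with the same boundary are ambiently isotopic rel boundary if both complements have fundamental group $\Z$ (see \cite{CP}). Hence, there is a homeomorphism $\varphi$ that fixes $\partial h$ and sends $\Delta$ to the core.
\end{proof}

When $D_n$ is disconnected, we have no way to move its components independently. For this reason, it is convenient to attach $2$-handles in groups.

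\begin{definition}
Let $\alpha$ be a trivial $r$-string tangle in $B^3$. A \textit{block} is the ball $b=B^3\times I$, together with its \textit{cocore} $D=\alpha\times I$ and its \textit{attaching region} $H\subseteq B^3\times 0$, which is the exterior of $\alpha$. A \textit{hollow block} is a subset $b-\varphi(D)$, where $\varphi$ is a homeomorphism of $b$ that restricts to the identity on $\partial b$. A \textit{hollow $\R^4$} is a smooth manifold presented by attaching finitely many hollow blocks to $B^4$ along disjoint handlebodies and then removing all boundary.
\end{definition}
\noindent A block with $r=1$ is a $2$-handle. In general, $b$ is the union of $H\times I$ and $r$ $2$-handles whose cocores form $D$. So attaching a block is the same as attaching $2$-handles along a framed link in $H$, and $H$ is a regular neighborhood of the union of this link with some arcs. Attaching $b-D$ and removing the boundary only adds an open collar. Since $\varphi$ extends by the identity, attaching a hollow block does not change the homeomorphism type of the interior of a manifold. In particular, a hollow $\R^4$ is homeomorphic to $\R^4$.

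\begin{example}\label{double}
Apply Lemma \ref{homeo} to a Casson handle with one double point at each stage, all of the same sign. Now turn $h$ upside down, so that its core becomes its cocore, and use it as the $2$-handle of $X_J$. Removing the image of the cocore under $\varphi^{-1}$ leaves a hollow handle that still contains $D_n$. The boundary of $D_n$ is the $n$-fold untwisted Whitehead double $J'$ of $J$, with all clasps of whichever sign we chose. So $X_{J'}$ embeds in the resulting hollow $\R^4$ inside $X_J$.
\end{example}

Freedman and Taylor observed that a Casson handle acquires a smooth core once a suitable link becomes slice. The next lemma follows their idea, and shows that a hollow $\R^4$ can provide the slice disks.

\begin{lemma}\label{core}
There is a countable collection $\mathcal{E}$ of hollow $\R^4$'s, and an assignment to each Casson handle $CH$ of a compact submanifold $P(CH)$ of some member of $\mathcal{E}$, with the following property. Let $M$ be a connected $4$-manifold. Suppose that $CH_1,\ldots,CH_k$ and $P(CH_1),\ldots,P(CH_k)$ are disjointly embedded in $M$, meeting $\partial M$ exactly in the attaching regions of the Casson handles. Then the attaching circles bound disjoint, smoothly embedded disks in $M$ that induce their $0$-framings. Modulo $H_2(P(CH_i))$, the $i^{\text{th}}$ disk is homologous rel boundary to a disk in $CH_i$.
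\end{lemma}

\begin{proof}
We start with the construction of $P(CH)$. Choose $n$ and $\varphi$ by Lemma \ref{homeo}. Let $h_1,\ldots,h_r$ be the $2$-handles that make up the neighborhood of $D_n$. Applying the same lemma to the Casson handle in each $h_j$ gives an integer $m>n$ and homeomorphisms $\varphi_j$ of $h_j$, fixing the boundary, that send the core of $h_j$ into the complement of $D_m$.

We can view $h$ as a block with cocore $D_n$. Its attaching region $H\subseteq\partial h$ is the exterior of the union of $d_n$ with some arcs, so we may assume that $H$ contains $a$ and misses each $h_j$. We can also view each $h_j$ upside down, as a block with attaching region $h_j\cap\partial h$. Let $B'$ be a copy of $h$ with its orientation reversed. Attach separate copies of these $r+1$ blocks to $B'$ by the identity on their attaching regions, and hollow them using $\varphi,\varphi_1,\ldots,\varphi_r$. The first hollow block contains the core of $h$ and the others contain $D_m$. So the resulting hollow $\R^4$ contains a copy of the manifold $P(CH)$ obtained from $B'$ by attaching $0$-framed $2$-handles along $a\cup d_m$. There are only countably many pairs of towers $T_n\subseteq T_m$. We make these choices once for each pair that occurs, and let $\mathcal{E}$ be the resulting collection.

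Next, we locate a planar surface in $CH$. Let $T'\subseteq\inter(T_m)$ be the result of shrinking $T_m$ along a boundary collar. Its attaching circle $a'$ is joined to $a$ by an annulus $F_0$ in this collar. Choose a small smooth ball $B\subseteq\inter(CH)$ and identify it with $h$, which gives a second embedding of $T_m$ in $CH$. Both embeddings induce on $T_m$ the spin structure that extends over $h$. Since $T_m$ is a $1$-handlebody and $CH$ is simply connected, they are ambiently isotopic. So we may assume that $B$ is the union of $T'$ and $2$-handles with cocores $D_m$. The annulus $F_0$ meets $T'$ only in $a'$. After making $F_0$ transverse to the cores of these $2$-handles and thinning the handles, it meets them in parallel copies of their cocores. Then $F=F_0-\inter(B)$ is a connected planar surface bounded by $a$ and a link $\ell\subseteq\partial B$. This link consists of $a'$ and $0$-framed parallel copies of components of $d_m$. The normal framing of $F_0$ induces the $0$-framing on $a$ and on each component of $\ell$.

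Finally, join $B$ to the $0$-handle $B'$ of $P(CH)$ by a tube in $M$ that otherwise avoids $B$, $F$, and $P(CH)$. Because $B'$ is the mirror image of $B$, the union of the two balls and the tube contains a product concordance from $\ell$ to the corresponding link in $\partial B'$. That link bounds disjoint parallel copies of cores of the $2$-handles of $P(CH)$. The union of $F$, the concordance, and these disks is an embedded disk, and the $0$-framings match along each circle. It differs from the union of $F$ and immersed disks in $B$ by a cycle in the boundary sum of $B$ and $P(CH)$, which gives the claim about homology. For several Casson handles, we choose the tubes to be disjoint from each other and from all of the other balls, surfaces, and manifolds $P(CH_i)$.
\end{proof}

To apply this lemma, we need two standard ways of finding Casson handles. Both come from \cite{C}. The second is the main step in the proof of the topological $h$-cobordism theorem, and it can also be found in Section 10 of \cite{F} and Chapter 9 of \cite{GS}.

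\begin{emb}
Let $D_1,\ldots,D_k$ be immersed disks in a simply connected $4$-manifold $Y$ whose boundaries form a link in $\partial Y$. Suppose that $D_i\cdot D_j=0$ for $i\neq j$, and that there are classes $\beta_j\in H_2(Y)$ of even square with $D_i\cdot\beta_j=\delta_{ij}$. Then the disks are homotopic rel boundary to the first stage disks of disjoint Casson handles, attached with the framings for which $D_i\cdot D_i=0$.
\end{emb}

\begin{whit}
Let $\{x_i\}$ and $\{y_j\}$ be two finite families of disjointly embedded spheres with trivial normal bundles in a simply connected, spin $4$-manifold. Suppose that each family has simply connected complement and that $x_i\cdot y_j=\delta_{ij}$. After an isotopy of $\{y_j\}$, the excess intersections are paired by Whitney circles that, with their Whitney framings, are the attaching circles of disjoint Casson handles in the exterior of all the spheres.
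\end{whit}

\begin{theorem}\label{shaved}
Let $B$ be a flat topological $4$-ball in an $\R^4$. Then a neighborhood of $B$ embeds in a finite end-sum of members of $\mathcal{E}$.
\end{theorem}

\begin{proof}
Double a compact, connected, smooth neighborhood of $B$, and kill the fundamental group by spin surgeries away from $B$. The result is a closed, simply connected, spin $4$-manifold with signature zero. By \cite{W}, it becomes diffeomorphic to some $\#k\,S^2\times S^2$ after stabilizing away from $B$. Removing a point, we obtain an embedding of a neighborhood of $B$ in $M=\R^4\#k\,S^2\times S^2$. Let $x_i,y_i$ denote the standard pairs of spheres in $M$.

The first step is to replace these by spheres that miss $B$. Notice that $M-B$ is simply connected and carries $H_2(M)$. Choose a small smooth ball in $M-B$ and $k$ split Hopf links in its boundary. Their components bound immersed disks outside of both balls that, when capped off in the small ball, represent the classes of $x_i$ and $y_i$. These disks satisfy the hypotheses of Casson's Embedding Theorem, so we can replace them by disjoint, $0$-framed Casson handles. Let $N_1$ be the end-sum of the corresponding members of $\mathcal{E}$. Lemma \ref{core} now provides spheres $x_i',y_i'$ with trivial normal bundles in $(M\natural N_1)-B$, which are disjoint except for a single transverse point in each $x_i'\cap y_i'$. They are homologous to $x_i,y_i$ because $H_2(N_1)=0$.

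Next, consider the families $\{x_i'\}$ and $\{y_j\}$ in $M\natural N_1$. Each has geometrically dual spheres, so Casson's Whitney Circle Lemma applies. Let $N_2$ be the end-sum of the members of $\mathcal{E}$ that correspond to the resulting Casson handles. Then Lemma \ref{core} provides disjoint, framed Whitney disks in $M\natural N_1\natural N_2$. So after an isotopy of $\{y_j\}$, the two families meet only in a single point of each $x_i'\cap y_i$. It follows that surgery on either family produces the same manifold. Surgery on $\{y_j\}$ produces $N_1\natural N_2$, while surgery on $\{x_i'\}$ does not disturb a neighborhood of $B$.
\end{proof}

Recall that $U$ is defined in \cite{FT} as a countable end-sum of solutions to \textit{link-slice problems}. Such a problem is a link together with flat topological slice disks, and a solution is any smoothing in which these disks are smooth. The choice of solutions is arbitrary. Being a solution only involves a compact set, so each summand can be chosen to be shaved in a larger $\R^4$. This is the only feature of the construction that we need.

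\begin{cor}\label{sum}
If the sequence $E_1,E_2,\ldots$ lists each member of $\mathcal{E}$ infinitely often, then $\natural_{n=1}^\infty E_n$ is universal.
\end{cor}

\begin{proof}
Write $U=\natural_{i=1}^\infty R_i$ with each $R_i$ shaved in some $\R^4$. By Theorem \ref{shaved}, each $R_i$ is shaved in a finite end-sum of the $E_n$. We can use disjoint sets of indices for different $i$. So $U$ embeds in $\natural_{n=1}^\infty E_n$, and every $\R^4$ embeds in $U$.
\end{proof}

\section{A universal $\R^4$ whose end embeds in a Stein surface}

We now move the hollow $\R^4$'s from the previous section into a Stein surface, in such a way that they can all be recovered by a compact modification.

Recall from \cite{E} and \cite{G4} that a compact Stein surface remains Stein after attaching $1$-handles, or attaching $2$-handles along a Legendrian link with framings one less than the contact framings. If this is repeated infinitely many times, then the union of the interiors is an open Stein surface. Our first lemma is a version of the framing adjustments in \cite{AM2} and \cite{AY}, arranged so that it takes place near a single Legendrian knot.

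\begin{lemma}\label{thread}
Let $\Theta$ be a tubular neighborhood of a Legendrian knot in the boundary of a compact Stein surface $W$. Identify $\Theta$ with $\partial D^2\times D^2\subseteq\partial(D^2\times D^2)=S^3$, preserving orientation and sending the contact framing to the product framing. Then the attaching regions of the blocks of any hollow $\R^4$ can be isotoped in $S^3$ into $\Theta$ so that attaching the blocks to $W$, without hollowing them, amounts to attaching Stein $2$-handles.
\end{lemma}

\begin{proof}
Let $\Lambda\subseteq S^3$ be the framed link that corresponds to the blocks. A neighborhood of a Legendrian knot is modeled on the $1$-jet space of the circle, so we can describe Legendrian links in $\Theta$ by fronts in an annulus. The closure of the positive braid $\sigma_1\cdots\sigma_{p-1}$ is a front without cusps. It describes a Legendrian knot $C_p$ that is unknotted in $S^3$, and its contact framing exceeds its Seifert framing by $p-1$. Take one copy of $C_p$ for each component of $\Lambda$, placed in disjoint parallel solid tori. These copies bound disjoint disks in $S^3$ whose union does not separate $\Theta$.

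Put a Legendrian representative of $\Lambda$ in a small Darboux ball in $\Theta$ that misses the disks. Then form the Legendrian connected sum of each component with its copy of $C_p$, using arcs in $\Theta$ that miss the interiors of the disks. The resulting link is still isotopic to $\Lambda$ in $S^3$, and each contact framing has increased by $p$. By choosing $p$ large and then stabilizing, we can arrange for each given framing to be one less than the contact framing. The attaching regions are regular neighborhoods of the union of $\Lambda$ with arcs. These arcs can be pushed off the core of $S^3-\Theta$, and hence into $\Theta$, without moving the link.
\end{proof}

The next theorem is the main step in our construction.

\begin{theorem}\label{A}
There is an $\R^4$, denoted $A$, and a compact submanifold $P$ of a hollow $\R^4$ that satisfy the following properties:
\begin{enumerate}
\item\label{stein} $A$ embeds in an open Stein surface $S$, and some proper ray in $A$ is also proper in $S$, and
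\item\label{univ} $A\natural R$ is universal whenever $R$ is an $\R^4$ in which $P$ embeds.
\end{enumerate}
\end{theorem}

\begin{proof}
Give $W_0=S^1\times B^3$ its standard Stein structure. A Legendrian representative of $S^1\times\{\text{pt}\}$ has a neighborhood $S^1\times Q$ in $\partial W_0$, where $Q=[-1,1]^2$ has coordinates $(y,z)$ and the contact form is $dz-y\,d\theta$. Each circle $S^1\times(0,z)$ is Legendrian, and its contact framing is the product framing. Let $Q_0$ be a small disk around $(0,\frac12)$ and let $Q_-=[-1,1]\times[-1,0]$. Choose disjoint closed intervals $I_1,I_2,\ldots\subseteq(-1,0)$ that converge to $-1$, and let $Q_n=[-\frac12,1]\times I_n$ for $n\geq 1$.

By the proof of Theorem 3.1 in \cite{G4}, a kinky handle with sufficiently many positive double points can be attached to any framed Legendrian knot using Stein handles in a neighborhood of that knot. Iterating this, we attach a Casson handle $CH_0$ inside $S^1\times Q_0$, along the central circle with its product framing, so that each stage consists of Stein handles. Let $P=P(CH_0)$. Next, let $E_1,E_2,\ldots$ be as in Corollary \ref{sum}. For each $n\geq1$, use Lemma \ref{thread} to attach the blocks of $E_n$ inside $S^1\times Q_n$.

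Define $S$ to be the union of $\inter(W_0)$, the Casson handle $CH_0$, and the interiors and open attaching regions of all of these blocks. The blocks accumulate only at points of $\partial W_0$ that do not belong to $S$. So $S$ is a manifold in which the blocks form a locally finite family. It is the union of the interiors of compact Stein surfaces, the $n^{\text{th}}$ consisting of $W_0$, the first $n$ stages of $CH_0$, and the blocks of $E_1,\ldots,E_n$. Each is obtained from the previous one by attaching Stein handles, so $S$ is Stein. Define $A\subseteq S$ by hollowing every block as in the corresponding $E_n$. Then $A$ is homeomorphic to the interior of $W_0\cup CH_0$. Since $CH_0$ is homeomorphic to an open $2$-handle that cancels the $1$-handle of $W_0$, we see that $A$ is an $\R^4$. A ray in the first stage of $CH_0$ that runs out to its deleted boundary is proper in both $A$ and $S$. So property (\ref{stein}) holds.

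We turn to property (\ref{univ}). Form $A\natural R$ along this ray. Applying Lemma \ref{core} to $CH_0\natural R$ gives a smoothly embedded $2$-handle in $A\natural R$ that is attached to $W_0$ along the central circle of $S^1\times Q_0$ with the product framing. It is disjoint from all of the blocks. Consider the union of this handle and a collar $S^1\times Q\times I\subseteq W_0$. The $3$-ball $Q\times I$ can be written as the product of a disk and an interval, with one end the disk over which the handle is attached and the other end $Q_-$. So this union is diffeomorphic to $D^2\times Q_-$, by a diffeomorphism that identifies $S^1\times Q_-$ with $\partial D^2\times Q_-$ in the obvious way.

Let $N\subseteq A\natural R$ be the interior of the union of $D^2\times Q_-$ with all of the hollow blocks. The frontier of each $Q_n$ in $\inter(Q_-)$ is a proper arc, and its product with $\inter(D^2)$ is a properly embedded $\R^3$ in $N$. These form a locally finite family. The $n^{\text{th}}$ one cuts off the interior of the union of $D^2\times Q_n$ with its hollow blocks, which is diffeomorphic to $E_n$ by Lemma \ref{thread}. What remains is the product of $\inter(D^2)$ with a simply connected open subset of the plane, which is a standard $\R^4$. Therefore, $N$ is diffeomorphic to $\natural_{n=1}^\infty E_n$, and Corollary \ref{sum} completes the proof.
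\end{proof}
\noindent The embedding of $N$ is far from proper, since every $E_n$ passes through the same compact $2$-handle. This is why $A\natural R$ can contain $U$ without having $U$ as an end-summand.

It remains to choose $R$. We will find it using the following consequence of Freedman's classification, which will be needed again in the next section.

\begin{lemma}\label{engulf}
Let $X$ be a compact, simply connected, smooth $4$-manifold bounded by a homology sphere. Let $G\subseteq\inter(X)$ be a compact, contractible, smooth $4$-manifold with $X-G$ simply connected. Ambiently attach $0$- and $1$-handles to $G$, followed by finitely many disjoint hollow blocks. Then every compact subset of the resulting union lies, together with $G$, in a shaved $\R^4$ in $\inter(X)$.
\end{lemma}

\begin{proof}
The double $DG$ is homeomorphic to $S^4$ by \cite{F}. Form $X\#DG$ by summing along the second half of the double. The closed complements of $G$ in $X$ and in $X\#DG$ are smooth and simply connected, with the same boundary and the same intersection form. After drilling an arc between the two boundary components, their boundary is a homology sphere. So they are homeomorphic rel boundary by \cite{F} (see also \cite{Bo}), and the pairs $(X,G)$ and $(X\#DG,G)$ are homeomorphic. It follows that $G$ lies in the interior of a flat ball $B\subseteq\inter(X)$.

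Since $X-G$ is simply connected, an ambient isotopy fixing $G$ moves the $0$- and $1$-handles into $\inter(B)$. For each hollow block $b-\varphi(D)$, extend $\varphi^{-1}$ to $X$ by the identity. This sends the part of the compact set in that block into $b-D$, from where it can be isotoped arbitrarily close to the attaching region. Thus, some homeomorphism of $X$ fixes $G$ and sends the compact set into $\inter(B)$. The preimage of $\inter(B)$ is an $\R^4$ containing both sets, and we can shrink it to a shaved one.
\end{proof}

Recall that the Akbulut cork from \cite{A} is a compact, contractible $4$-manifold $W$ with an involution $\tau$ of its boundary. By \cite{F}, $\tau$ extends to a homeomorphism of $W$. Akbulut and Matveyev showed in \cite{AM1} that $W$ has a Stein structure, and that $\partial W$ contains a Legendrian knot $\lambda$ with Thurston--Bennequin number $0$ such that $\tau(\lambda)$ bounds a smoothly embedded disk in $W$.

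\begin{theorem}\label{V}
There is a universal $\R^4$, denoted $V$, that is obtained by twisting a copy of $W$ in an $\R^4$, denoted $V'$, that embeds in an open Stein surface.
\end{theorem}

\begin{proof}
Let $A$ and $P$ be given by Theorem \ref{A}, and let $E$ be the hollow $\R^4$ containing $P$. Use Lemma \ref{thread} to attach the blocks of $E$ to $W$ in a neighborhood $\Theta$ of $\lambda$. Away from the blocks, attach Stein $2$-handles along Legendrian knots that generate $\pi_1(\partial W)$. Then, for each $2$-handle so far (including those in the blocks), attach one more along the Legendrian connected sum of a meridian and a right-handed trefoil. These last knots can be taken to have Thurston--Bennequin number $1$ and to be mutually unlinked. The resulting compact Stein surface $S_0$ has an intersection form with matrix $\left(\begin{smallmatrix}*&I\\ I&0\end{smallmatrix}\right)$, so it is bounded by a homology sphere. After adding a boundary collar, $W$ and the blocks lie in its interior. Both $S_0$ and $S_0-W$ are simply connected.

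Now twist $W$. The knot $\lambda$ then bounds a smooth disk in the reglued cork. This disk induces the Seifert framing, which equals the contact framing. So the interior of the union of its tubular neighborhood with the hollow blocks is a copy of $E$, and it contains $P$. The part of $P$ outside the interior of the cork is a compact subset of the hollow blocks. By Lemma \ref{engulf}, this compact set and $W$ lie in a shaved $\R^4$ in $S_0$, which we denote by $R'$. Twisting $W$ in $R'$ produces an $\R^4$, denoted $R$, that contains $P$.

Let $V=A\natural R$ and $V'=A\natural R'$. Property (\ref{univ}) of Theorem \ref{A} ensures that $V$ is universal. Since $R'$ is shaved in $S_0$, property (\ref{stein}) gives an embedding of $V'$ in an end-sum of $S$ and $\inter(S_0)$. This end-sum is Stein, exactly as in the proof of Lemma 4.2 in \cite{B}.
\end{proof}

\begin{cor}\label{notU}
The universal $\R^4$'s $V$ and $U$ are not diffeomorphic.
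\end{cor}

\begin{proof}
Lemma 3.6 of \cite{B} provides a compact $4$-manifold $Y\subseteq U$ that does not embed in any Stein surface with either orientation. The absorption property shows that $U$ is the end-sum of infinitely many copies of itself. So the complement of every compact subset of $U$ contains a copy of $Y$. On the other hand, $V-W=V'-W$ embeds in a Stein surface.
\end{proof}

\section{Torus surgeries and uncountably many universal $\R^4$'s}

To vary the end of $V$, we construct an $\R^4$ for each prime $p$ that is invisible to Seiberg--Witten theory modulo other primes but kills it modulo $p$.

We only use the integer-valued Seiberg--Witten invariants $SW(Z,\mathfrak{s})$ of closed $4$-manifolds with $b^+>1$, for spin$^c$ structures whose moduli spaces have dimension zero. Three facts are required. First, the canonical spin$^c$ structure of a symplectic manifold has invariant $\pm1$ by \cite{T2}. Second, all invariants vanish if $Z$ contains an embedded sphere of square zero whose homology class has infinite order (see \cite{FS1}). For the third, suppose that $T$ is a torus in a contractible submanifold $G\subseteq Z$. Let $Z(k)$ be the result of $1/k$-surgery on $T$, with respect to a push-off of a primitive curve on $T$ that is nullhomologous in $G-T$. The spin$^c$ structures on the various $Z(k)$ are identified by restricting to $Z-G$. Up to the choice of signs, the product formula of \cite{MMS} (see also \cite{FPS}) gives
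\begin{equation}\label{mms}
SW(Z(k),\mathfrak{s})=SW(Z,\mathfrak{s})+k\,c(\mathfrak{s}),
\end{equation}
where $c(\mathfrak{s})$ is an integer that does not depend on $k$.

Next, we fix some notation. Apply Example \ref{double} to the left-handed trefoil $J$, using negative clasps. The resulting Whitehead double is the mirror image $\overline{K}$ of an iterated positive double $K$ of the right-handed trefoil. By \cite{AM1}, $K$ has a Legendrian representative with Thurston--Bennequin number $1$, so $X_K$ is Stein. Let $X_K^+$ be the compact Stein surface obtained from $X_K$ by attaching a Stein $2$-handle along a meridian of $K$.

\begin{lemma}\label{gate}
There is an $\R^4$, denoted $B_0$, that contains $X_{\overline K}$ and a compact, contractible $4$-manifold $G$ with a torus $T\subseteq G$ as above, such that:
\begin{enumerate}
\item for each $k\in\Z$, the result $B_k$ of $1/k$-surgery on $T$ is an $\R^4$, and
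\item $B_1$ is shaved in the complement of a symplectic torus of square zero in a closed symplectic $4$-manifold, and this complement has $b^+>1$.
\end{enumerate}
\end{lemma}
\noindent The submanifolds $G$ and $X_{\overline K}$ are allowed to intersect, and in fact they must.

\begin{proof}
We start with a family of closed manifolds obtained by the link surgery of \cite{FS2}. Let $C_+$ and $C_-$ be curves on a Heegaard torus in $S^3$ that meet once and bound meridian disks on its positive and negative sides. Let $\Sigma$ be a regular neighborhood of $C_+\cup C_-$ in the torus, viewed as a disk with two bands. Let $O_\pm$ be a small circle that links the band containing $C_\pm$, and let $c\subseteq\inter(\Sigma)$ be parallel to $\partial\Sigma$. Then $O_+\cup O_-\cup c$ is the Borromean rings. Write $M_k$ for the result of $1/k$-surgery on $c$ in the exterior of $O_+\cup O_-$. So $M_0$ is the exterior of the unlink and $M_1$ is the exterior of a Whitehead link.

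The $K3$ surface contains three disjoint nuclei by \cite{GM}, and it has a symplectic form for which their fibers are symplectic by \cite{G3}. Each nucleus contains a section and a cusp neighborhood. So the two circle factors of its fiber bound disjoint $(-1)$-framed disks, the vanishing cycles. Take two copies of $K3$ and remove a neighborhood of a fiber of the first nucleus from each. Define $Z_k$ by gluing these to the boundary components of $M_k\times S^1$, identifying the circle factors of the fibers with $S^1$ and the meridians of $O_\pm$, and the normal circles with the longitudes. Since the Whitehead link is fibered with linking number zero, $Z_1$ is a symplectic sum of the two $K3$ surfaces with a torus bundle over a torus. Let $X\subseteq Z_0$ be the closed complement of one of the four unused nuclei. Its boundary is a homology sphere. It is simply connected because the two pieces from the $K3$ surfaces are simply connected and $\pi_1(M_0\times S^1)$ is normally generated by the boundary.

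Next, we locate Gompf's cork in $X$. The meridian disk of $C_\pm$ is punctured once by $O_\pm$ and misses $O_\mp$. So it provides an annulus from $\{\pm1\}\times C_\pm$ to a meridian of $O_\pm$ in the complement of $[-1,1]\times\Sigma$. This is the configuration used in the proofs of Theorems 1.2 and 1.5 of \cite{G6}. Following those proofs, use three of the four vanishing cycles to ambiently attach $2$-handles to $[-1,1]\times\Sigma\times S^1$ along $\{\pm1\}\times C_\pm\times\{\theta_\pm\}$ and $\{1\}\times\{\text{pt}\}\times S^1$, where $\theta_+\neq\theta_-$. Then delete neighborhoods of the cores of the first two handles, extended by the annuli $[-1,1]\times C_\pm\times\{\theta_\pm\}$. Gompf shows that the result $G$ is a contractible $2$-handlebody, and that $1/k$-surgery on $T=\{0\}\times c\times S^1$ amounts to regluing $G$ by a diffeomorphism of its boundary. He also identifies $\partial G$ with $\pm1$-surgery on a knot whose meridian is a circle $\{1\}\times\{\text{pt}\}\times S^1$. This circle normally generates $\pi_1(\partial G)$, and the fourth vanishing cycle shows that it is nullhomotopic in $X-\inter(G)$. So $X-G$ is simply connected by the Seifert--van Kampen Theorem. By construction, $1/k$-surgery on $T$ turns $Z_0$ into $Z_k$.

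We now find $X_{\overline K}$. A splitting sphere for the unlink gives a sphere of square zero in $M_0\times S^1$. Choose an arc that joins the boundary components of $M_0$ and crosses the splitting sphere once. Its product with $S^1$, capped off by two vanishing cycles, is a sphere of square $-2$ that meets the first sphere once. A neighborhood of the two spheres is a punctured $S^2\times S^2$ in $X$. Since $S^2\times S^2$ is the double of $X_J$, we obtain an embedding of $X_J$ in $X$. By general position, we may assume that $G$ misses the $0$-handle of $X_J$ and meets its $2$-handle in neighborhoods of finitely many cocores. Choose a neighborhood of another cocore that is disjoint from $G$, and regard it as the $2$-handle of $X_J$. Then $G\cup X_J$ is obtained from $G$ by attaching a $0$-handle, some $1$-handles, and this $2$-handle. By Example \ref{double}, the union still contains $X_{\overline K}$ after the $2$-handle is hollowed. So Lemma \ref{engulf} provides a shaved $\R^4$ in $X$, denoted $B_0$, that contains both $G$ and $X_{\overline K}$.

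Regluing $G$ does not change homeomorphism types, so each $B_k$ is an $\R^4$. Finally, $B_1$ is shaved in $Z_1$ and its closure misses a symplectic fiber of the nucleus that we removed. The other unused nuclei show that the complement of this fiber has $b^+>1$.
\end{proof}

Fix a compact, smooth neighborhood $K_0\subseteq B_0$ of $G\cup X_{\overline K}$, and let $K_k\subseteq B_k$ be the result of the surgery. The next proof uses the sphere from Lemma 3.6 of \cite{B}.

\begin{lemma}\label{divisible}
Suppose that $K_k$ and $X_K^+$ are disjointly embedded in a closed, connected $4$-manifold $Z$ with $b^+>1$. Then every Seiberg--Witten invariant of $Z$ is divisible by $k$. If $k=1$, then replacing $K_1$ with $K_p$ multiplies every invariant by $\pm p$.
\end{lemma}

\begin{proof}
Let $Z'$ be obtained from $Z$ by replacing $K_k$ with $K_0$, so that $Z=Z'(k)$. Then $Z'$ contains disjoint copies of $X_K$ and $X_{\overline K}$. With suitable orientations, the knot $K\#\overline K$ is slice. So an ambient boundary sum of these two manifolds contains an embedded sphere of square zero that represents the sum of their generators. This class has infinite order, because it pairs nontrivially with the class of the additional $2$-handle in $X_K^+$. Hence, the invariants of $Z'$ vanish. Both claims now follow from (\ref{mms}).
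\end{proof}

For a nonempty set $\alpha$ of primes, let $B_\alpha$ be the end-sum of infinitely many copies of $B_p$ for each $p\in\alpha$. Using the manifolds from Theorem \ref{V}, define $V_\alpha=V\natural B_\alpha$ and $V'_\alpha=V'\natural B_\alpha$.

\begin{lemma}\label{noq}
If $q$ is a prime that does not belong to $\alpha$, then $K_q$ does not embed in $V'_\alpha$.
\end{lemma}

\begin{proof}
Suppose that it does. By compactness, $K_q$ embeds in $R\natural B_{p_1}\natural\cdots\natural B_{p_r}$ for some shaved $R$ in $V'$ and some $p_1,\ldots,p_r\in\alpha$ with $r\geq1$. Theorem \ref{V} ensures that $R$ is shaved in a compact Stein surface. Form the Weinstein boundary sum of this Stein surface, $X_K^+$, and a plumbing of the disk cotangent bundles of $T^2$ and $S^2$. By \cite{EH}, the result embeds symplectically in a closed symplectic $4$-manifold. The zero section $T^2$ is Lagrangian and has a dual sphere, so it becomes symplectic after a perturbation of the form (Lemma 1.6 of \cite{G3}). Take $r$ parallel copies of this torus, and form the symplectic sum along each with a copy of the closed manifold from Lemma \ref{gate}.

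This produces a closed symplectic $4$-manifold with $b^+>1$ that contains $X_K^+$, $R$, and $r$ shaved copies of $B_1$, all with disjoint closures. So it contains $R\natural B_1\natural\cdots\natural B_1$ in the complement of $X_K^+$. It has a Seiberg--Witten invariant equal to $\pm1$. Now replace the $i^{\text{th}}$ copy of $K_1$ with $K_{p_i}$, one index at a time. By the second claim of Lemma \ref{divisible}, the resulting closed manifold has an invariant equal to $\pm p_1\cdots p_r$. However, it contains disjoint copies of $K_q$ and $X_K^+$. So the first claim of that lemma shows that $q$ divides $p_1\cdots p_r$, which is a contradiction.
\end{proof}

\begin{theorem}\label{many}
Each $V_\alpha$ is a universal $\R^4$. A prime $p$ belongs to $\alpha$ if and only if $K_p$ embeds in the complement of every compact subset of $V_\alpha$. Consequently, there are continuum many diffeomorphism types of universal $\R^4$'s.
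\end{theorem}

\begin{proof}
Each $V_\alpha$ is universal because it contains $V$. If $p\in\alpha$, then any compact subset of $V_\alpha$ misses one of the summands $B_p$, and hence misses a copy of $K_p$. If $p\notin\alpha$, then Lemma \ref{noq} shows that $K_p$ does not embed in $V_\alpha-W=V'_\alpha-W$. So the oriented diffeomorphism type of $V_\alpha$ determines $\alpha$. Forgetting orientations identifies each $V_\alpha$ with at most one other, which leaves continuum many diffeomorphism types.
\end{proof}

\begin{remark}
The summands $B_\alpha$ may be of independent interest. If $\alpha\subseteq\beta$, then $B_\alpha$ embeds in $B_\beta$. Otherwise, Lemma \ref{noq} provides a compact subset of $B_\alpha$ that does not embed in $B_\beta$. So the partial order on compact equivalence classes from \cite{G1} contains a copy of the nonempty sets of primes, ordered by inclusion.
\end{remark}

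\begin{thebibliography}{MMS}

\bibitem[A]{A} S. Akbulut, \textit{A fake compact contractible $4$-manifold}, J. Differential Geom. 33 (1991), 335--356.

\bibitem[AM1]{AM1} S. Akbulut and R. Matveyev, \textit{Exotic structures and adjunction inequality}, Turkish J. Math. 21 (1997), 47--53.

\bibitem[AM2]{AM2} S. Akbulut and R. Matveyev, \textit{A convex decomposition theorem for $4$-manifolds}, Internat. Math. Res. Notices (1998), 371--381.

\bibitem[AY]{AY} S. Akbulut and K. Yasui, \textit{Cork twisting exotic Stein $4$-manifolds}, J. Differential Geom. 93 (2013), 1--36.

\bibitem[B]{B} J. Bennett, \textit{Exotic smoothings via large $\R^4$'s in Stein surfaces}, arXiv:1410.6454.

\bibitem[Bo]{Bo} S. Boyer, \textit{Simply-connected $4$-manifolds with a given boundary}, Trans. Amer. Math. Soc. 298 (1986), 331--357.

\bibitem[C]{C} A. Casson, \textit{Three lectures on new infinite constructions in $4$-dimensional manifolds}, in \`A la recherche de la topologie perdue, Progr. Math. 62, Birkh\"auser, 1986, 201--244.

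\bibitem[CP]{CP} A. Conway and M. Powell, \textit{Characterisation of homotopy ribbon discs}, Adv. Math. 391 (2021), 107960.

\bibitem[DF]{DF} S. De Michelis and M. Freedman, \textit{Uncountably many exotic $\R^4$'s in standard $4$-space}, J. Differential Geom. 35 (1992), 219--254.

\bibitem[E]{E} Y. Eliashberg, \textit{Topological characterization of Stein manifolds of dimension $>2$}, Internat. J. Math. 1 (1990), 29--46.

\bibitem[EH]{EH} J. Etnyre and K. Honda, \textit{On symplectic cobordisms}, Math. Ann. 323 (2002), 31--39.

\bibitem[EHL]{EHL} S. Eli, J. Hom, and T. Lidman, \textit{Distinguishing exotic $\R^4$'s with Heegaard Floer homology}, arXiv:2601.08767.

\bibitem[F]{F} M. Freedman, \textit{The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982), 357--453.

\bibitem[FPS]{FPS} R. Fintushel, B. D. Park, and R. Stern, \textit{Reverse engineering small $4$-manifolds}, Algebr. Geom. Topol. 7 (2007), 2103--2116.

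\bibitem[FQ]{FQ} M. Freedman and F. Quinn, \textit{Topology of $4$-manifolds}, Princeton Math. Series 39, Princeton University Press, 1990.

\bibitem[FS1]{FS1} R. Fintushel and R. Stern, \textit{Immersed spheres in $4$-manifolds and the immersed Thom conjecture}, Turkish J. Math. 19 (1995), 145--157.

\bibitem[FS2]{FS2} R. Fintushel and R. Stern, \textit{Knots, links, and $4$-manifolds}, Invent. Math. 134 (1998), 363--400.

\bibitem[FT]{FT} M. Freedman and L. Taylor, \textit{A universal smoothing of four-space}, J. Differential Geom. 24 (1986), 69--78.

\bibitem[G1]{G1} R. Gompf, \textit{An infinite set of exotic $\R^4$'s}, J. Differential Geom. 21 (1985), 283--300.

\bibitem[G2]{G2} R. Gompf, \textit{An exotic menagerie}, J. Differential Geom. 37 (1993), 199--223.

\bibitem[G3]{G3} R. Gompf, \textit{A new construction of symplectic manifolds}, Ann. of Math. 142 (1995), 527--595.

\bibitem[G4]{G4} R. Gompf, \textit{Handlebody construction of Stein surfaces}, Ann. of Math. 148 (1998), 619--693.

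\bibitem[G5]{G5} R. Gompf, \textit{Minimal genera of open $4$-manifolds}, Geom. Topol. 21 (2017), 107--155.

\bibitem[G6]{G6} R. Gompf, \textit{Infinite order corks}, Geom. Topol. 21 (2017), 2475--2484; arXiv:1603.05090.

\bibitem[GM]{GM} R. Gompf and T. Mrowka, \textit{Irreducible $4$-manifolds need not be complex}, Ann. of Math. 138 (1993), 61--111.

\bibitem[GS]{GS} R. Gompf and A. Stipsicz, \textit{$4$-manifolds and Kirby calculus}, Grad. Stud. Math. 20, Amer. Math. Soc., 1999.

\bibitem[MMS]{MMS} J. Morgan, T. Mrowka, and Z. Szab\'o, \textit{Product formulas along $T^3$ for Seiberg--Witten invariants}, Math. Res. Lett. 4 (1997), 915--929.

\bibitem[T1]{T1} C. Taubes, \textit{Gauge theory on asymptotically periodic $4$-manifolds}, J. Differential Geom. 25 (1987), 363--430.

\bibitem[T2]{T2} C. Taubes, \textit{The Seiberg--Witten invariants and symplectic forms}, Math. Res. Lett. 1 (1994), 809--822.

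\bibitem[Tay]{Tay} L. Taylor, \textit{An invariant of smooth $4$-manifolds}, Geom. Topol. 1 (1997), 71--89.

\bibitem[W]{W} C. T. C. Wall, \textit{On simply-connected $4$-manifolds}, J. London Math. Soc. 39 (1964), 141--149.

\end{thebibliography}

\end{document}
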